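\documentclass[12pt]{amsart}

\usepackage{amssymb,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Teich}{\textit{Teich}}
\newcommand{\QF}{\textit{QF}}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\theoremstyle{remark}
\newtheorem*{example*}{Example}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{Classification of Weil--Petersson totally geodesic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine the algebraic curves in the moduli space $\M_g$, $g>1$,
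  which are totally geodesic for the Weil--Petersson metric. They are
  exactly the families of orbifold covers of a hyperbolic sphere with
  four cone points.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g>1$. Its Teichm\"uller
space $\Teich(S)$ and moduli space $\M_g$ carry the Weil--Petersson
metric, a negatively curved K\"ahler metric. An irreducible algebraic
curve $C\subset\M_g$ is \emph{Weil--Petersson totally geodesic} if an
irreducible component $M$ of its preimage in $\Teich(S)$ is a totally
geodesic submanifold.

Serv\'an \cite{S} proved that totally geodesic subvarieties are locally
rigid. Following a suggestion of McMullen, he asked whether they all
come from coverings. Hu and Zuo \cite{HZ} showed that every totally
geodesic curve is an arithmetic Teichm\"uller curve, and so comes from
a branched cover of a torus. Using a compactness theorem of Eskin,
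Mirzakhani and Mohammadi, they also showed that there are finitely many
in each genus. But $\M_g$ contains infinitely many arithmetic
Teichm\"uller curves, and these results do not say which of them are
totally geodesic. We answer that question here. We begin with the model
case.

\begin{example*}[see \cite{CL}]
  Let $\O$ be a hyperbolic sphere with four cone points of orders
  $p_1,\dots,p_4$, and put $w_i=2\cos(\pi/p_i)$. On the disc
  $\Teich(\O)$, the values $x,y,z$ of $2\cosh(\ell/2)$ for three
  standard simple closed geodesics satisfy Fricke's equation
  \begin{equation} \label{cubic}
    x^2+y^2+z^2-xyz+k_1x+k_2y+k_3z+k_0=0,
  \end{equation}
  where
  \begin{equation} \label{k}
    \begin{gathered}
      k_1=w_1w_2+w_3w_4,\quad k_2=w_1w_3+w_2w_4,\quad k_3=w_1w_4+w_2w_3,\\
      k_0=w_1^2+w_2^2+w_3^2+w_4^2+w_1w_2w_3w_4-4 .
    \end{gathered}
  \end{equation}
  An orbifold covering $S\to\O$ embeds $\Teich(\O)$ in $\Teich(S)$, and
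  its image in $\M_g$ is a totally geodesic algebraic curve.
\end{example*}

Our main result is that there are no other examples.

\begin{theorem} \label{main}
  An irreducible algebraic curve $C\subset\M_g$ is Weil--Petersson
  totally geodesic if and only if it is the image of $\Teich(\O)$ for
  an orbifold covering $S\to\O$ of a hyperbolic sphere with four cone
  points.
\end{theorem}

Thus $C$ is a family of covers of the sphere, branched over four
points, in which all points of a branched fibre have the same
ramification index.

The proof takes its starting point from Kim \cite{Ki}. He extended the
Weil--Petersson potential holomorphically to quasifuchsian space, and
used the fact that a holomorphic function there is determined by its
values on the diagonal. We apply this principle to the derivative of
the potential, which is the Bers embedding. It shows that $M$ lies on a
straight line in the Bers embedding based at any of its points; compare
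the affine geometry of Bers slices in \cite{LS}. We then follow these
lines beyond quasifuchsian space. We also use the structure theorem of
Hu and Zuo (Theorem~\ref{HZ}), and the method of Gaiotto, Moore and
Neitzke \cite{GMN} of computing cross-ratios by WKB asymptotics.

The central step recovers Fricke's equation before any covering is
known to exist. (See Theorem~\ref{cubic theorem} for the precise
statement.)

\begin{theorem} \label{key}
  Let $M$ be a lift of a totally geodesic curve. Then $M$ is invariant
  under twisting along the cylinders of each periodic direction, and
  the normalized hyperbolic lengths of three such directions satisfy an
  equation of the form \eqref{cubic}.
\end{theorem}

The coefficients of this equation are then computed in two ways, one
using cusps and one using cone metrics. The two answers are the two
sides of Jensen's inequality, and equality produces the covering.

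We treat only curves, and only closed surfaces. No claim is made about
subvarieties of higher dimension or about surfaces with punctures.

\subsection*{Plan of the paper}
Section 2 collects the results we use and fixes notation. Section 3
constructs the holomorphic extension and proves twist invariance.
Section 4 derives the cubic equation, and Section 5 locates the roots
of its discriminants. Theorem~\ref{main} is proved in Section 6.

\section{Preliminaries}

\subsection*{Quasifuchsian space}
A projective structure on a Riemann surface is an equation
$\psi''+q\psi=0$ for $(-\frac12)$-differentials $\psi$. Two such
structures differ by a holomorphic quadratic differential. Holonomy is
always taken in $PGL_2(\C)$, and $\tr^2$ denotes the squared trace of a
representative of determinant one.

A point $(X,\overline Y)$ of
$\QF(S)=\Teich(S)\times\overline{\Teich(S)}$ determines a quasifuchsian
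projective structure on $X$. It depends holomorphically on
$(X,\overline Y)$ and is Fuchsian on the diagonal. At a diagonal point,
its derivative in the second variable sends a tangent vector to a
constant multiple of the Weil--Petersson dual quadratic differential
(see \cite{IT}, \cite{M}).

\begin{lemma}[\cite{Ki}] \label{identity}
  If $U\subset\C^n$ is a domain, a holomorphic function on
  $U\times\overline U$ which vanishes on the diagonal is zero.
\end{lemma}

\subsection*{The theorem of Hu and Zuo}
The following is Theorem B of \cite{HZ}, for closed surfaces.

\begin{theorem} \label{HZ}
  Let $C\subset\M_g$ be a totally geodesic algebraic curve with lift
  $M$. For $X\in M$, let $\phi$ be a quadratic differential
  Weil--Petersson dual to $T_XM$. Then:
  \begin{enumerate}
  \item $M$ is the Teichm\"uller disc generated by $\phi$;
  \item in each periodic direction, all maximal cylinders of $\phi$
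    have the same height;
  \item the holonomy vectors of the saddle connections of $\phi$
    generate a lattice $L$.
  \end{enumerate}
\end{theorem}

Fix such an $M$ for the rest of the paper. Choose an oriented basis of
$L$ and write $M=\{X_\tau:\tau\in\H\}$, where $L=\Z+\tau\Z$ in the flat
coordinate $z=\int\sqrt\phi$ of $X_\tau$. Any primitive vector of $L$
can be made horizontal in this way, so results about the horizontal
direction apply to all such vectors.

The horizontal direction is periodic. The common height of its
cylinders divides the vertical component of every saddle connection,
and equals that of one of them. It is therefore $\Im\tau$.

A \emph{vertex} is a point whose flat coordinate, measured from a zero
of $\phi$, lies in $L$. A vertex $v$ has cone angle $p_v\pi$, with
$p_v\ge2$, and the zeros are the vertices with $p_v\geq3$. Put
\[
  w_v=2\cos(\pi/p_v).
\]

\subsection*{Pieces}
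Cut $X_\tau$ along the core curves of its horizontal cylinders, and
prolong each half-cylinder to an infinite one. The components $P$ do
not depend on $\tau$. We call them \emph{pieces}. Each end $A$ of a
piece is a copy of $\{\Im z>0\}/m_A\Z$, with vertices at the integers.
Let $A'$ be the other end coming from the same cylinder. We choose
origins so that $X_\tau$ is obtained by the identifications
$z+z'=\tau$.

A zero $v$ is surrounded by $p_v$ half-discs, each lying in an end. We
call these its \emph{corners}. Corners $a,b,c$ will lie in ends
$A,B,C$ respectively.

Write the complete Fuchsian structure of $P$ in the flat coordinate as
$\psi''+q_P\psi=0$. In each end, $q_P$ is a holomorphic function of
$e^{2\pi iz/m_A}$ which vanishes at the puncture. At a zero of angle
$p\pi$ we have $q_P\sim(1-4/p^2)/4z^2$. Consider the equation
\begin{equation} \label{ode}
  \psi''+q_P\psi=\tfrac14u^2\psi,\qquad u\in\C .
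\end{equation}
In each end it has solutions
$\psi_A^\pm=e^{\pm uz/2}\varphi^\pm$, where $\varphi^\pm$ is periodic
and tends to $1$ at the puncture. By the recursion for Fourier
coefficients, $\psi^+_A$ is meromorphic in $u$, with poles only at
negative multiples of $2\pi i/m_A$. Also $\psi_A^-(u)=\psi_A^+(-u)$.

Glue the projective local systems of solutions on the pieces by the
rule
\begin{equation} \label{glue}
  \psi_A^+=e^{s/2}\psi_{A'}^-,\qquad \psi_A^-=e^{-s/2}\psi_{A'}^+ ,
\end{equation}
with the same $s\in\C$ for every cylinder. This defines a
representation $\rho(u,s)$ of $\pi_1S$, and
$\rho(-u,-s)=\rho(u,s)$.

\subsection*{Twisting}
The \emph{horizontal twist flow} on $\Teich(S)$ twists along all the
horizontal core curves by the same hyperbolic distance. It is the
Hamiltonian flow of the sum of their lengths \cite{W1}. The length of a
curve which crosses the cores is proper along its orbits, with positive
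second derivative \cite{Ke}.

\subsection*{Cone metrics}
For $\theta>0$, assign to each end $A$ of a piece $P$ the cone angle
$\pi\theta m_A$. Summing over the vertices of $P$, we have
$\sum m_A=\sum p_v$ and $\chi(P)=\sum(1-p_v/2)$. Hence
\begin{equation} \label{threshold}
  \chi(P)+\tfrac12\theta\sum_A m_A=0
  \quad\text{at}\quad
  \theta=\theta_P:=1-\frac{2\,\#\{\text{vertices of }P\}}{\sum_v p_v}\in(0,1).
\end{equation}
For $0<\theta\le\theta_P$ there is a unique conformal metric on $P$ of
area one and constant curvature with these cone angles \cite{Mc},
\cite{T}. Its curvature $K$ is a positive multiple of
$\theta-\theta_P$.

This metric is real analytic in $\theta\in(0,\theta_P]$. Indeed, after
the singularities are removed with Green's functions, the conformal
factor satisfies Liouville's equation with a weight which is analytic
in $\theta$, with values in $L^r$ for some $r>1$. For $K\le0$ the
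linearized equation is invertible on functions of mean zero in
$W^{2,r}$, so the implicit function theorem applies.

\section{A holomorphic extension and the twist flow}

Let $\psi''+q^F_\tau\psi=0$ be the Fuchsian structure of $X_\tau$ in the
flat coordinate. Let $q_\tau$ be $q_\tau^F$ minus its mean over a core
curve of a fixed horizontal cylinder $C_1$. By Cauchy's theorem this
mean does not depend on the height of the curve. Let $m$ be a common
multiple of the $m_A$, and put $t=e^{2\pi i\tau/m}$.

\begin{proposition} \label{holomorphic}
  On each compact subset of a piece $P$, the potential $q_\tau$ is a
  holomorphic function of $t$ near $t=0$, with value $q_P$ at $t=0$.
  Moreover $q_\tau-q_\tau^F\to0$ as $t\to0$.
\end{proposition}
\begin{proof}
  Let $q(\tau,\overline{\tau'},z)$ be the potential of the
  quasifuchsian structure $(X_\tau,\overline{X_{\tau'}})$. By
  Theorem~\ref{HZ}(1), its derivative in $\overline{\tau'}$ on the
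  diagonal is a multiple of $\phi=dz^2$. Thus
  $\partial_z\partial_{\overline{\tau'}}\,q$ vanishes on the diagonal,
  and by Lemma~\ref{identity} it vanishes everywhere. Modulo constants
  in $z$, the potential $q$ is therefore independent of $\tau'$. It
  follows that $q_\tau$ is holomorphic in $\tau$. It has period $m$,
  because $X_{\tau+m}$ and $X_\tau$ are the same flat surface.

  As $t\to0$, the hyperbolic metric of $X_\tau$ converges smoothly on
  compact subsets of $P$ to that of $P$ (see \cite{W2}). So
  $q_\tau^F\to q_P$. The mean of $q_P$ in an end is zero, which gives
  both assertions.
\end{proof}

\begin{proposition} \label{twist}
  For all but countably many small $u>0$, the disc $M$ contains a twist
  line of the form $\{\rho(u,s):\Im s=\mathrm{const}\}$.

  Consequently $M$ is invariant under the horizontal twist flow, and
  there is a real analytic function $u$ on $M$ such that the core curve
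  of each end $A$ has length $m_Au$. Each level set of $u$ is a single
  twist line.
\end{proposition}
\begin{proof}
  Consider $\psi''+q_\tau\psi=\frac14E\psi$ on $X_\tau$. The traces of
  loops contained in the pieces are holomorphic in $(t,E)$ near
  $(0,0)$. Define $\kappa(t,E)$ by requiring that the core of $C_1$, of
  circumference $m_1$, have $\tr^2=4\cosh^2(m_1\sqrt\kappa/2)$. Since
  $\kappa(0,E)=E$, we may use $(t,\kappa)$ as coordinates near $(0,0)$.

  By Proposition~\ref{holomorphic}, the Fuchsian structure of $X_\tau$
  belongs to this family and tends to $(0,0)$ as $t\to0$. The
  hyperbolic length of the core of $C_1$ is real analytic in $t\neq0$
  and tends to zero. So for all but countably many small $u>0$ there is
  a small Jordan curve $J$ around $t=0$ such that $(t,u^2)$ is Fuchsian
  for $t\in J$. Fix such a $u$, and put $\kappa=u^2$.

  For a loop in a piece, $\tr^2$ is holomorphic in $t$ and real on $J$.
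  Hence it is constant in $t$. The holonomy of each piece is therefore
  conjugate to that of \eqref{ode}, which is irreducible for small $u$.

  In particular, each cylinder has solutions $e^{\pm uz/2}\varphi^\pm$
  with $\varphi^\pm$ periodic. At $t=u=0$ the periodic solutions form a
  line, spanned by a function of mean one. So for all small $(t,u)$ we
  may normalize $\varphi^\pm$ to have mean one. These solutions are then
  holomorphic in $t$ near either boundary of the cylinder, and at $t=0$
  they become $\psi_A^\pm$. The mean does not depend on the height, so
  the bases at the two ends are related by \eqref{glue} with $s=u\tau$.

  The conjugacy between a piece at $t$ and the same piece at $0$
  rescales these bases holomorphically in $t$. Hence the holonomy of
  $X_\tau$ is obtained by gluing the local systems \eqref{ode}, using in
  the $i$-th cylinder a parameter
  \[
    s_i=u\tau+\epsilon_i(t),\qquad
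    \epsilon_i\text{ holomorphic},\quad \epsilon_i(0)=0 .
  \]
  Fuchsian gluings of fixed pieces differ by real twists. So $\Im s_i$
  is constant along the lift of $J$ to $\H$. Then
  $\Im(\epsilon_i-\epsilon_j)$ is constant on $J$, and
  $\epsilon_i=\epsilon_j$. The common value $s$ increases by $mu$ on
  each circuit of $J$, so it sweeps out a full horizontal line. This
  proves the first assertion.

  A real analytic function on $M$ which vanishes on uncountably many
  twist lines is zero. This gives the invariance and the
  proportionality of lengths.

  The minima of the length of a transverse curve on the twist lines
  form a connected smooth curve meeting each line once. Since $M$ is
  symplectic and a multiple of $u$ generates the flow, $du$ does not
  vanish on $M$. So $u$ is strictly monotone on this curve.
\end{proof}

Let $\K$ be the field generated over $\C$ by the functions
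$\tr^2\gamma$ on $M$, for $\gamma\in\pi_1S$. By
Proposition~\ref{twist}, a polynomial relation among them holds on $M$
if and only if it holds for all $\rho(u,s)$. We therefore also regard
$\K$ as a field of meromorphic functions of $(u,s)$.

\begin{lemma} \label{periodic}
  A meromorphic function of $u\in\C$ which is algebraic over $\K$ has
  period $2\pi iN$ for some integer $N>0$.
\end{lemma}
\begin{proof}
  Start at a point of $M$. Twist by $s'$ in the direction $\tau$, and
  then by $s''$ horizontally. By Proposition~\ref{twist} the result
  lies in $M$. These points fill an open set, since $u$ is not constant
  along the first flow. Their holonomy is algebraic in $e^{s'}$ and
  $e^{s''}$. So $\K$ has transcendence degree at most two.

  Now $e^u$ is algebraic over $\K$, and $\K$ contains a function which
  depends on $s$. A function $f(u)$ algebraic over $\K$ is therefore
  algebraic over $\C(e^u)$. Its translates by $2\pi i\Z$ satisfy the
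  same polynomial equation, so two of them coincide.
\end{proof}

\section{The cubic equation}

We write $f\doteq g$ if $f/g$ is a constant of modulus one. Let
$\langle\cdot,\cdot\rangle$ be the Wronskian divided by $u$. For a
corner $a$, let $\psi_a^\pm$ be the solutions $\psi_A^\pm$ normalized
with the origin of $z$ at the zero of $a$. If $a,b$ are corners lying
$j$ steps apart at a zero of angle $p\pi$, with $0<j<p$, put
\[
  W_{ab}(u)=\langle\psi_a^+,\psi_b^+\rangle,\qquad
  [a,b]=\frac{\sin(\pi j/p)}{\sin(\pi/p)} .
\]
The choices of $\sqrt{dz}$ affect $W_{ab}$ only by a root of unity. We
fix them once and for all.

\begin{lemma} \label{bessel}
  As the integer $N$ tends to $+\infty$, $W_{ab}(u+2\pi iN)$ tends to
  $[a,b]$ times a constant of modulus one, independent of $u$.
\end{lemma}
\begin{proof}
  Write $u+2\pi iN=2ik$, so that $k\to\infty$ and $\arg k\to0$. On the
  ray $z=iy$ we have $\psi_a^+=e^{-ky}\varphi(y)$, where
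  \[
    \varphi(y)=1+\int_y^\infty\frac{1-e^{-2k(y'-y)}}{2k}\,
    q_P(iy')\,\varphi(y')\,dy' .
  \]
  Here $|q_P(iy)|\le\mathrm{const}\cdot y^{-2}$ for all $y>0$. Put
  $\zeta=kz$. Near the zero, \eqref{ode} converges to
  \[
    \psi_{\zeta\zeta}+\Bigl(1+\frac{1/4-1/p^2}{\zeta^2}\Bigr)\psi=0 .
  \]
  By dominated convergence in the integral equation, $\psi_a^+$
  converges to the solution asymptotic to $e^{i\zeta}$ in its own
  half-plane. This is a multiple of $\sqrt\zeta\,H^{(1)}_{1/p}(\zeta)$.
  The lemma now follows from the continuation formula
  \cite[10.11.3]{D},
  \[
    \sin(\nu\pi)H^{(1)}_\nu(\zeta e^{j\pi i})=
    -\sin((j-1)\nu\pi)H_\nu^{(1)}(\zeta)
    -e^{-\nu\pi i}\sin(j\nu\pi)H_\nu^{(2)}(\zeta). \qedhere
  \]
\end{proof}

Given a corner $a$, choose two other corners $b,c$ at the same zero,
and set
\[
  R_a=\frac{W_{ab}W_{ac}}{W_{bc}}\cdot\frac{[b,c]}{[a,b][a,c]} .
\]

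\begin{proposition} \label{exact}
  Up to $\doteq$, the function $R_a$ depends only on the end $A$
  containing $a$. Denote it by $R_A$. Then
  \begin{equation} \label{factor}
    W_{ab}^2\doteq[a,b]^2R_AR_B,\qquad R_AR_{A'}\doteq R,
  \end{equation}
  where $R$ is the same for all cylinders. Furthermore,
  $x=2\cosh u$ belongs to $\K$.
\end{proposition}
\begin{proof}
  Take a saddle connection which crosses one cylinder from a corner $a$
  to a corner $a'$, and has holonomy $n+\tau$. By \eqref{glue},
  $\psi_a^+=e^{(s+nu)/2}\psi_{a'}^-$. Hence
  \[
    I(a,a'):=\frac{\langle\psi_a^+,\psi_{a'}^+\rangle^2}{R_aR_{a'}}
    \doteq\frac{e^{s+nu}}{R_aR_{a'}} .
  \]
  This expression involves six solutions, and is unchanged if any of
  them, or the Wronskian, is rescaled. It is therefore a projective
  invariant of six fixed points of conjugates of core curves.

  Let $\Omega$ be an algebraic closure of the field of meromorphic
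  functions of $(u,s)$. The representation $\rho$ is Zariski dense, so
  it is determined up to conjugacy by the functions $\tr^2$. An
  automorphism $\Phi$ of $\Omega$ over $\K$ thus carries $\rho$ to a
  conjugate of itself. It follows that $I(a,a')$ is algebraic over
  $\K$. It is fixed by $\Phi$ whenever $\Phi$ fixes all the multipliers
  $e^{m_Au}$, since these distinguish the two fixed points.

  For a second such saddle connection, from $b$ to $b'$ with holonomy
  $n'+\tau$, the quotient $I(a,a')/I(b,b')$ depends only on $u$. By
  Lemma~\ref{periodic}, the function $R_aR_{a'}/R_bR_{b'}$ is periodic.
  By Lemma~\ref{bessel}, its limit along $u+2\pi iN$ is a constant of
  modulus one. So it equals that constant. This proves that $R_A$ is
  well defined, and gives the second identity in \eqref{factor}. The
  first identity follows from the definition of $R_a$.

  We now know that $I(a,a')/I(b,b')\doteq e^{(n-n')u}$. The integers
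  $n-n'$ have greatest common divisor one. Indeed, the length of a
  horizontal saddle connection is such a difference, and the horizontal
  saddle connections together with those crossing one cylinder contain
  a triangulation, so that their holonomies generate $L$.

  Let $\Phi$ be as above. Since $\cosh(m_Au)\in\K$, we have
  $\Phi(e^u)=\omega e^{\pm u}$, where $\omega^{m_A}=1$ for all $A$. The
  substitution $(u,s)\mapsto(-u,-s)$ fixes $\K$. After composing with
  it we may assume that the sign is $+$. Then $\Phi$ fixes each
  $I(a,a')$, hence each $e^{(n-n')u}$, and so $\omega=1$. Thus every
  $\Phi$ fixes $x$.
\end{proof}

Put
\[
  G_A(u)=R_A(u)R_A(-u).
\]
Let $u_n$ be the length function of Proposition~\ref{twist} for the
direction $n+\tau$, and put $y_n=2\cosh u_n$. Write $y=y_0$ and
$z=y_1$. From now on, the flat coordinate appears only where it is
named as such.

\begin{theorem} \label{cubic theorem}
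  There are real constants $k_0,\dots,k_3$ such that $x,y,z$ satisfy
  \eqref{cubic} on $M$. For every horizontal cylinder,
  \begin{equation} \label{Pi}
    (x^2-4)^2G_AG_{A'}\doteq\Pi_1(x):=(x^2-4)(x^2+k_1x+k_0)
    +k_2k_3x+k_2^2+k_3^2 .
  \end{equation}
  The same holds in the directions $\tau$ and $1+\tau$, with the
  polynomials $\Pi_2$ and $\Pi_3$ obtained by permuting $k_1,k_2,k_3$.
\end{theorem}
\begin{proof}
  Let $\gamma$ be a core curve in the direction $n+\tau$, with holonomy
  $l(n+\tau)$. It crosses $l$ horizontal cylinders. In the bases
  $\psi^\pm$, each crossing is diagonal with entries
  $e^{\pm(s+nu)/2}$. The passages between cylinders have Wronskians as
  entries. So $\tr^2\gamma$ is a Laurent polynomial in $e^s$. By
  \eqref{factor}, its extreme terms are, up to $\doteq$,
  \[
    \bigl(R(-u)e^{s+nu}\bigr)^l\quad\text{and}\quad
    \bigl(R(u)e^{-s-nu}\bigr)^l .
  \]

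  Proposition~\ref{exact}, applied in the direction $n+\tau$, gives
  $y_n\in\K$. Hence $y_n$ is rational in $e^s$. Also
  $\tr^2\gamma=2+2\cosh(lu_n)$ is a monic polynomial of degree $l$ in
  $y_n$. Therefore
  \begin{equation} \label{yn}
    y_n=\alpha_+(u)e^{s+nu}+\beta_n(u)+\alpha_-(u)e^{-s-nu},\qquad
    \alpha_+\alpha_-\doteq G_AG_{A'} .
  \end{equation}
  The coefficients $\alpha_\pm$ do not depend on $n$: their moduli do
  not, and both exponential terms are positive on the twist lines in
  $M$. Eliminating $s$ gives
  \begin{equation} \label{conic}
    (y-\beta_0)^2+(z-\beta_1)^2-x(y-\beta_0)(z-\beta_1)
    +(x^2-4)\alpha_+\alpha_-=0 .
  \end{equation}
  By analytic continuation, we obtain on all of $M$ a relation
  \begin{equation} \label{first}
    y^2+z^2-xyz+b(x)y+c(x)z+e(x)=0 .
  \end{equation}
  Any two of $1,\tau,1+\tau$ form a basis of $L$, so there are two more
  relations of this kind. One of them is
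  \begin{equation} \label{second}
    x^2+z^2-xyz+\tilde a(y)x+\tilde c(y)z+\tilde e(y)=0 .
  \end{equation}

  On a horizontal twist line, each value of $y$ above the minimum is
  taken twice. By \eqref{yn}, the two values of $z$ are different. So,
  for $(x,y)$ in an open set, \eqref{first} and \eqref{second} are the
  same quadratic equation in $z$. Thus $c(x)=\tilde c(y)$ is a constant
  $k_3$. By symmetry, $b$ is a constant $k_2$ and $\tilde a$ is a
  constant $k_1$. Comparing the remaining terms shows that
  $e(x)-x^2-k_1x$ is a constant $k_0$. This proves \eqref{cubic}.

  Comparison of \eqref{cubic} with \eqref{conic} now gives
  \begin{equation} \label{centre}
    \beta_0=\frac{2k_2+k_3x}{x^2-4},\qquad
    \beta_1=\frac{2k_3+k_2x}{x^2-4},\qquad
    \alpha_+\alpha_-=\frac{\Pi_1(x)}{(x^2-4)^2} . \qedhere
  \end{equation}
\end{proof}

Let $\overline w_A>0$ be the average of $w_v$ over the $m_A$ vertices on
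the boundary of the end $A$. The next result evaluates $\Pi_1$ at the
point where the pieces have cusps.

\begin{proposition} \label{cusp}
  For every horizontal cylinder,
  \[
    k_2+k_3=4\,\overline w_A\overline w_{A'},\qquad
    \Pi_1(2)=(4\,\overline w_A\overline w_{A'})^2 .
  \]
\end{proposition}
\begin{proof}
  At $u=0$, equation \eqref{ode} is the Fuchsian structure of $P$.
  Normalize its developing map to be asymptotic to the flat coordinate
  in the end $A$. The cusps of the neighbouring ends then lie in order
  on a horizontal line, and advance by $m_A$ on going once around $A$.

  Let $a$ be a corner of $A$ at a zero $v$. Let $b,c$ be the two
  adjacent corners, whose cusps lie at $\zeta_b$ and $\zeta_c$. Then
  $[a,b]=[a,c]=1$ and $[b,c]=w_v$. The solutions $\psi_b^+$ and
  $\psi_c^+$ correspond to the points $\zeta_b$ and $\zeta_c$, so
  \[
    \lim_{u\to0}|uR_A|=w_v/|\zeta_b-\zeta_c| .
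  \]
  Multiply by $|\zeta_b-\zeta_c|$ and sum over the corners of $A$.
  Since $w_v=0$ when $p_v=2$, we find $|uR_A|\to\overline w_A$. As
  $x^2-4\sim4u^2$ and $\Pi_1(2)=(k_2+k_3)^2$, the assertion follows from
  \eqref{Pi}, except for the sign of $k_2+k_3$.

  By \eqref{yn} and \eqref{centre}, the minimum of $y$ on a twist line
  is
  \[
    \bigl(2k_2+k_3x+2\sqrt{\Pi_1(x)}\bigr)/(x^2-4).
  \]
  If $k_2+k_3<0$, this stays bounded as $x\to2$, contrary to the collar
  lemma.
\end{proof}

\section{Roots of the discriminant}

The polynomial $\Pi_1$ is monic of degree four. In this section we show
that its roots are real, and identify two of them.

\begin{lemma} \label{nonvanishing}
  Let $P$ be a piece. Suppose that $u_0\notin i\R$, or that
  $u_0=i\pi\theta$ with $0<\theta\le\theta_P$. Then all $W_{ab}$ and
  $R_A$ belonging to $P$ are finite and nonzero at $u_0$.
\end{lemma}
\begin{proof}
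  The solutions $\psi_a^+$ are holomorphic and nonzero at $u_0$. Put
  $o_A=\ord_{u_0}R_A$. By \eqref{factor},
  $o_A+o_B=2\ord_{u_0}W_{ab}\ge0$. It suffices to show that the largest
  value $o^*$ of $o_A$ on $P$ is not positive. Suppose it is, and call
  an end \emph{high} if $o_A=o^*$.

  For three corners at a zero, we have
  $W_{bc}\psi_a^+\pm W_{ac}\psi_b^+\pm W_{ab}\psi_c^+=0$, up to roots of
  unity in the coefficients. So the least order of the three
  coefficients occurs twice. Equivalently, the largest of
  $o_A,o_B,o_C$ occurs twice. Hence, if one corner at a zero is high,
  then all but at most one are.

  In the universal cover of $P$, two zeros joined by a horizontal
  saddle connection have two ends in common. It follows that all but at
  most one corner is high at every zero, and that neighbouring zeros
  share a high end. Two high corners at a zero have $W_{ab}(u_0)=0$. So
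  the solutions $\psi^+_A$ of the high ends all span the same line
  $\C\psi$, which is invariant under monodromy.

  In each end, $\psi$ is asymptotic to a nonzero multiple of
  $e^{\pm u_0z/2}$, where $z$ is the flat coordinate. The sign is $+$ in
  at least one end. The form $\psi^{-2}$ has constant multipliers, no
  zeros on $P$, and a double pole at each of the $N\ge0$ zeros of
  $\psi$. Counting its degree on the compactification of $P$ gives
  \[
    2N=\chi(P)-\frac{u_0}{2\pi i}\sum_A\pm m_A .
  \]
  Since $\chi(P)<0$, this is impossible if $u_0\notin i\R$. If
  $u_0=i\pi\theta$, the right side is strictly less than
  $\chi(P)+\frac12\theta\sum m_A$, which is at most zero by
  \eqref{threshold}. This is again a contradiction.
\end{proof}

For two corners at a zero, define the cross-ratio
\[
  F_{ab}=\frac{\langle\psi_a^+,\psi_b^+\rangle
    \langle\psi_a^-,\psi_b^-\rangle}
  {\langle\psi_a^+,\psi_a^-\rangle\langle\psi_b^+,\psi_b^-\rangle}
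  \doteq W_{ab}(u)W_{ab}(-u).
\]
By \eqref{factor},
\begin{equation} \label{FG}
  F_{ab}^2\doteq[a,b]^4G_AG_B .
\end{equation}

\begin{proposition} \label{simple zero}
  For each end $A$ of $P$, the function $G_A(i\pi\theta)$ is finite and
  nonzero for $0<\theta<\theta_P$, and has a simple zero at $\theta_P$.
\end{proposition}
\begin{proof}
  We first show that, for $0<\theta\le\theta_P$, equation \eqref{ode}
  with $u=i\pi\theta$ is the projective structure of the cone metric of
  Section 2. By analyticity it is enough to treat small $\theta$.

  The traces of the monodromy are entire in $u^2$, and real for small
  $u^2>0$ by Proposition~\ref{twist}. So they are real for
  $u=i\pi\theta$. For small $\theta$ the monodromy is close to
  Fuchsian, and hence preserves a round disc close to the Fuchsian one.
  The developing map sends any prescribed compact part of $P$ into this
  disc, once $\theta$ is small enough.

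  In an end, with flat coordinate $z$, we have
  $\psi_A^+/\psi_A^-=e^{i\pi\theta\zeta}$, where $\zeta-z$ decays
  exponentially in $\Im z$, uniformly as $\theta\to0$. In the coordinate
  $\zeta$, the invariant disc is one side of a horizontal line. It is
  the upper side at $\theta=0$, and hence for small $\theta$. So the
  whole end develops into the disc. The pulled-back hyperbolic metric
  has cone angles $\pi\theta m_A$, and by uniqueness it is a multiple of
  the cone metric.

  Now develop the cone metric into the model
  $4|d\xi|^2/(1+K|\xi|^2)^2$. The solution $\psi_a^+$ corresponds to the
  image $\xi_a$ of the cone point of $A$. The solution $\psi_a^-$
  corresponds to the other fixed point $-1/(K\overline{\xi_a})$ of the
  rotation about it. Therefore
  \[
    F_{ab}=\frac{K\,|\xi_a-\xi_b|^2}{(1+K|\xi_a|^2)(1+K|\xi_b|^2)} .
  \]
  This holds when the cone angles are not multiples of $2\pi$, and then
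  for all $\theta\le\theta_P$ by continuity. Lemma~\ref{nonvanishing}
  gives $\xi_a\ne\xi_b$ for $0<\theta\le\theta_P$. So $F_{ab}$ is finite
  and nonzero before $\theta_P$, and has a simple zero there. The same
  holds for $G_A$, which is a constant multiple of
  $F_{ab}F_{ac}/F_{bc}$.
\end{proof}

The flat coordinate changes are of the form $z\mapsto\pm z+\lambda$,
with $\lambda\in L$. Reducing $\lambda$ modulo $2L$ defines a
homomorphism $\pi_1S\to L/2L$, because loops around the zeros map to
$0$. We replace $S$ by the corresponding unramified cover. This changes
neither $L$ nor the conclusions of Theorem~\ref{HZ}. There is now a
holomorphic map
\[
  \varpi:X_\tau\longrightarrow\C/(\{\pm1\}\ltimes2L)\cong\mathbb P^1 .
\]
It is unramified away from the vertices, and has local degree $p_v$ at
$v$. The vertices form four fibres $V_1,V_2,V_3,V_4$, lying over
$0,1,\tau,1+\tau$ respectively. Let $\mathbb E_i$ denote the average
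over $V_i$ with weights $p_v$, and put
\[
  \nu_i=\mathbb E_i(1/p_v)=\#V_i/\deg\varpi\in(0,\tfrac12] .
\]

The horizontal pieces fall into two \emph{layers}, according as their
vertices lie in $V_1\cup V_2$ or in $V_3\cup V_4$. Each cylinder joins
the two layers.

\begin{proposition} \label{roots}
  The roots of $\Pi_1$ are $-2\cos\pi\mu_j$, for $j=1,\dots,4$, with
  $\mu_j\in[0,1)$. Two of the $\mu_j$ are $\nu_1+\nu_2$ and
  $\nu_3+\nu_4$, and the larger of these two is the largest of the
  four.

  The same holds for $\Pi_2$ with $\nu_1+\nu_3$ and $\nu_2+\nu_4$, and
  for $\Pi_3$ with $\nu_1+\nu_4$ and $\nu_2+\nu_3$.
\end{proposition}
\begin{proof}
  By \eqref{Pi}, Lemma~\ref{nonvanishing} and Proposition~\ref{cusp},
  the roots of $\Pi_1$ lie in $[-2,2)$.

  Fix $\theta\in(0,1)$, and compute orders at $u=i\pi\theta$. By
  \eqref{FG}, the parity of $\ord G_A$ is the same for all ends of a
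  piece. By \eqref{Pi} and the connectedness of $S$, it is the same for
  all ends of a layer. Proposition~\ref{simple zero} identifies
  $\theta_P$ as the first $\theta$ at which this parity is odd. So
  $\theta_P$ is constant on each layer. By \eqref{threshold}, its two
  values are $1-\nu_1-\nu_2$ and $1-\nu_3-\nu_4$. Call them
  $\theta'\le\theta''$.

  It follows from \eqref{Pi} and Proposition~\ref{simple zero} that
  $\Pi_1(2\cos\pi\theta)$ is nonzero for $\theta<\theta'$ and vanishes
  at $\theta'$. If $\theta'=\theta''$, the zero is double.

  Suppose that $\theta'<\theta''$ and that $\Pi_1$ does not vanish at
  $\theta''$. Then every $G_A$ in the layer belonging to $\theta'$ has a
  simple pole at $\theta''$. By \eqref{FG}, so does every $F_{ab}$ in
  that layer. Take three corners $a,b,c$ at one of its zeros. Let $n_a$
  be the endomorphism with eigenvectors $\psi_a^\pm$ and eigenvalues
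  $\pm1$, and define $n_b,n_c$ likewise. Then
  \[
    \tfrac12\tr n_a^2=1,\qquad \tfrac12\tr(n_an_b)=1-2F_{ab}.
  \]
  The Gram determinant of $n_a,n_b,n_c$ is thus
  $-16F_{ab}F_{bc}F_{ac}$ plus a quadratic polynomial in the $F$'s. It
  has a pole of order exactly three. But this determinant is a constant
  times the square of the meromorphic function $\tr(n_an_bn_c)$. This
  contradiction completes the proof for $\Pi_1$. The other two cases
  follow by changing the horizontal direction.
\end{proof}

\section{Proof of the classification}

Proposition~\ref{roots} supplies two roots of each discriminant. Since
the three discriminants belong to a single cubic, these determine the
rest.

\begin{lemma} \label{all roots}
  After relabelling the three directions if necessary, the roots of
  $\Pi_1$ are $-2\cos\pi(\nu_1\pm\nu_2)$ and $-2\cos\pi(\nu_3\pm\nu_4)$.
\end{lemma}
\begin{proof}
  Proposition~\ref{roots} attaches a list of four numbers in $[0,1)$ to
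  each direction. Relabel so that the list
  $\mu_1\ge\mu_2\ge\mu_3\ge\mu_4$ of $\Pi_1$ contains the largest of the
  twelve. Put
  \[
    \vartheta_{1,2}=\tfrac12(\mu_1\pm\mu_2),\qquad
    \vartheta_{3,4}=\tfrac12(\mu_3\pm\mu_4),
  \]
  and consider the constants \eqref{k} with $w_i=2\cos\pi\vartheta_i$.
  Direct expansion shows that for these constants
  \begin{gather*}
    \Pi_1(x)=\prod_\pm\bigl(x+2\cos\pi(\vartheta_1\pm\vartheta_2)\bigr)
    \bigl(x+2\cos\pi(\vartheta_3\pm\vartheta_4)\bigr),\\
    k_2+k_3=16\prod_\pm\cos\tfrac\pi2(\vartheta_1\pm\vartheta_2)
    \cos\tfrac\pi2(\vartheta_3\pm\vartheta_4),
  \end{gather*}
  and similarly with the indices permuted.

  The polynomial $\Pi_1$ determines $k_1$, $k_0$ and
  $(k_2\pm k_3)^2=\Pi_1(\pm2)$. Also $k_2+k_3>0$, both in this model and
  on $M$, by Proposition~\ref{cusp}. So our constants are those of the
  model, possibly after exchanging $k_2$ and $k_3$. The roots of the
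  other two discriminants are therefore $-2\cos\pi r$, with $r$ running
  through
  \begin{align}
    &\tfrac12\bigl(\mu_1+\mu_2\pm(\mu_3+\mu_4)\bigr),\quad
    \tfrac12\bigl(\mu_1-\mu_2\pm(\mu_3-\mu_4)\bigr); \label{list2}\\
    &\tfrac12\bigl(\mu_1+\mu_2\pm(\mu_3-\mu_4)\bigr),\quad
    \tfrac12\bigl(\mu_1-\mu_2\pm(\mu_3+\mu_4)\bigr). \label{list3}
  \end{align}

  In \eqref{list2}, every entry but $r_0=\frac12\sum\mu_j<2$ has modulus
  less than $1$. Proposition~\ref{cusp}, in the corresponding direction,
  shows that the product of the $\cos(\pi r/2)$ is positive. So $r_0<1$.
  Every entry of \eqref{list2} and \eqref{list3} has modulus at most
  $r_0$. Our labelling gives $r_0\le\mu_1$, that is,
  $\mu_1\ge\mu_2+\mu_3+\mu_4$. So all the entries lie in $[0,1)$, and
  they are the lists of Proposition~\ref{roots}.

  In each list, the largest entry and one other have sum
  $\Sigma=\sum\nu_i$. The first list gives $\Sigma>\mu_1$. The list
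  \eqref{list3} gives
  $\Sigma\in\{\mu_1+\mu_2,\ \mu_1+\mu_3,\ \mu_1-\mu_4\}$. Hence
  $\Sigma=\mu_1+\mu_i$, where $\{i,j\}=\{2,3\}$. The two distinguished
  entries of the first list are then $\mu_1$ and $\mu_i$. Those of
  \eqref{list2} differ by $\mu_j+\mu_4$, and those of \eqref{list3} by
  $\mu_j-\mu_4$.

  By Proposition~\ref{roots}, these two differences are also
  $|(\nu_1-\nu_2)\pm(\nu_3-\nu_4)|$. Therefore
  $\{\mu_j,\mu_4\}=\{|\nu_1-\nu_2|,|\nu_3-\nu_4|\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  Suppose that $C$ is totally geodesic, and put
  $\omega_i=2\cos\pi\nu_i$. Evaluating $\Pi_1(2)$ by
  Lemma~\ref{all roots} and by Proposition~\ref{cusp}, we find that for
  every horizontal cylinder
  \begin{equation} \label{equality}
    4\,\overline w_A\overline w_{A'}=(\omega_1+\omega_2)(\omega_3+\omega_4)>0 .
  \end{equation}
  Let $A$ be the end in the layer $V_1\cup V_2$. Let $\mathbb E$ denote
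  the average over cylinders, weighted by circumference. The
  Cauchy--Schwarz inequality gives
  \begin{align*}
    (\omega_1+\omega_2)(\omega_3+\omega_4)
    &=4\bigl(\mathbb E\sqrt{\overline w_A\overline w_{A'}}\bigr)^2
    \le(2\,\mathbb E\,\overline w_A)(2\,\mathbb E\,\overline w_{A'})\\
    &=(\mathbb E_1w_v+\mathbb E_2w_v)(\mathbb E_3w_v+\mathbb E_4w_v).
  \end{align*}
  On the other hand, $\cos\pi r$ is strictly concave on $[0,\frac12]$.
  By Jensen's inequality, $\mathbb E_iw_v\le\omega_i$, with equality only
  if $p_v$ is constant on $V_i$. So equality holds for each $i$, and
  $p_v$ takes a single value $p_i$ on $V_i$.

  Thus $\varpi$ is an orbifold covering of the sphere $\O_1$ with cone
  orders $p_1,\dots,p_4$. As $\tau$ varies over $\H$, we obtain
  $M=\Teich(\O_1)$.

  It remains to undo the passage to a cover of $S$. Let $\Gamma$ be the
  group of automorphisms of the universal cover of $X_\tau$ which
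  preserve $\phi$. It is discrete and does not depend on $\tau$. It
  contains both the orbifold group of $\O_1$ and the fundamental group
  of the original surface. The Teichm\"uller space of the quotient
  orbifold contains $M$ and is contained in $\Teich(\O_1)$, so it equals
  $M$. This orbifold is therefore a sphere with four cone points, or a
  torus with one. In the second case it is a double cover of such a
  sphere, with the same Teichm\"uller space. This gives the required
  covering $S\to\O$.

  The converse is well known (compare \cite{S}). Given $S\to\O$, choose
  a regular cover $\hat S\to\O$ which factors through $S$. Both
  $\Teich(\O)$ and $\Teich(S)$ are fixed sets of finite groups of
  isometries of $\Teich(\hat S)$, and the induced metrics are multiples
  of their own Weil--Petersson metrics. So $\Teich(\O)$ is totally
  geodesic in $\Teich(S)$. Its image in $\M_g$ is the image of a Hurwitz
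  curve, and is algebraic.
\end{proof}

\begin{remark*}
  A hyperbolic sphere with four cone points has Euler characteristic at
  most $-1/6$. The coverings in Theorem~\ref{main} therefore have degree
  at most $12(g-1)$. This makes the finiteness theorem of \cite{HZ}
  effective for closed surfaces: the curves can be listed from the
  quadruples of permutations of at most $12(g-1)$ letters, with product
  one and generating a transitive group, in which each permutation has
  cycles of a single length.
\end{remark*}

\begin{remark*}
  The absence of punctures is essential to our argument. The simple zero
  in Proposition~\ref{simple zero} comes from a flat cone metric of
  finite area, which does not exist on a piece containing a puncture.
  The parity arguments of Proposition~\ref{roots} depend on this zero.
\end{remark*}

\begin{thebibliography}{GMN}

\bibitem[CL]{CL} S. Cantat and F. Loray, \emph{Dynamics on character
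    varieties and Malgrange irreducibility of Painlev\'e VI equation},
  Ann. Inst. Fourier \textbf{59} (2009), 2927--2978.

\bibitem[D]{D} \emph{NIST Digital Library of Mathematical Functions},
  Chapter 10.

\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke,
  \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv.
  Math. \textbf{234} (2013), 239--403.

\bibitem[HZ]{HZ} T. Hu and K. Zuo, \emph{Finiteness of algebraic
    Weil--Petersson totally geodesic curves in pointed moduli spaces},
  arXiv:2610.35086.

\bibitem[IT]{IT} Y. Imayoshi and M. Taniguchi, \emph{An introduction to
    Teichm\"uller spaces}, Springer, 1992.

\bibitem[Ke]{Ke} S. Kerckhoff, \emph{The Nielsen realization problem},
  Ann. of Math. \textbf{117} (1983), 235--265.

\bibitem[Ki]{Ki} Y.-H. Kim, \emph{Holomorphic extensions of determinants
    of Laplacians}, arXiv preprint, 2004; see also arXiv:math/0505530.

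\bibitem[LS]{LS} B. Loustau and A. Sanders, \emph{Bi-Lagrangian
    structures and Teichm\"uller theory}, arXiv preprint, 2017.

\bibitem[M]{M} C. McMullen, \emph{The moduli space of Riemann surfaces
    is K\"ahler hyperbolic}, Ann. of Math. \textbf{151} (2000),
  327--357.

\bibitem[Mc]{Mc} R. McOwen, \emph{Point singularities and conformal
    metrics on Riemann surfaces}, Proc. Amer. Math. Soc. \textbf{103}
  (1988), 222--224.

\bibitem[S]{S} C. Serv\'an, \emph{Local rigidity of covering
    constructions and Weil--Petersson subvarieties of the moduli space
    of curves}, arXiv:2509.25523.

\bibitem[T]{T} M. Troyanov, \emph{Prescribing curvature on compact
    surfaces with conical singularities}, Trans. Amer. Math. Soc.
  \textbf{324} (1991), 793--821.

\bibitem[W1]{W1} S. Wolpert, \emph{On the symplectic geometry of
    deformations of a hyperbolic surface}, Ann. of Math. \textbf{117}
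  (1983), 207--234.

\bibitem[W2]{W2} S. Wolpert, \emph{The hyperbolic metric and the
    geometry of the universal curve}, J. Differential Geom. \textbf{31}
  (1990), 417--472.

\end{thebibliography}

\end{document}
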